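\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}
\newcommand{\sB}{\mathcal B}\newcommand{\sC}{\mathcal C}\newcommand{\sD}{\mathcal D}
\newcommand{\sF}{\mathcal F}\newcommand{\sG}{\mathcal G}\newcommand{\sH}{\mathcal H}
\newcommand{\sK}{\mathcal K}\newcommand{\sL}{\mathcal L}\newcommand{\sO}{\mathcal O}
\newcommand{\sX}{\mathcal X}\newcommand{\sY}{\mathcal Y}
\newcommand{\fp}{\mathfrak p}\newcommand{\ff}{\mathfrak f}\newcommand{\fm}{\mathfrak m}
\newcommand{\e}{\epsilon}\newcommand{\s}{\sigma}\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}\newcommand{\om}{\omega}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Diff}{Diff}
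\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Homotopically trivial automorphisms of elliptic surfaces]{On the homotopically trivial automorphisms of elliptic surfaces: an exotic holomorphic involution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an automorphism of a complex projective surface can be homotopic, and even topologically isotopic, to the identity without being $C^\infty$-isotopic to it. For every $m\geq6$ with $m\equiv2\pmod4$ we exhibit a simply connected properly elliptic surface $S$, with one multiple fibre of multiplicity $m$, such that $\Aut_\sharp(S)\cong\ZZ/2$ while $\Aut_*(S)$ is trivial.

The obstruction is a linear relation among the characteristic numbers of smooth $4$-manifold bundles over $S^2$. We derive it from $PU(2)$ monopoles, and we prove the gluing theorem that it requires.
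\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The group of biholomorphic self-maps of a compact connected complex manifold $X$ contains a chain of normal subgroups
\[
\Aut^0(X)\subset\Aut_*(X)\subset\Aut_\sharp(X)\subset\Aut_\ZZ(X)\subset\Aut_\QQ(X).
\]
The first is the identity component. The others consist of the automorphisms which are, respectively, $C^\infty$-isotopic to the identity, homotopic to it, trivial on integral cohomology, and trivial on rational cohomology. For Teichm\"uller theory the relevant one is $\Aut_*(X)$, the stabilizer of the complex structure in $\Diff^0(X)$. When it is trivial, $X$ is called \emph{rigidified} \cite{Ca}.

For surfaces, the study of the two largest subgroups goes back to Peters \cite{Pet}, and the whole chain was examined by Catanese and Liu \cite{CL}. The proofs known to us that $\Aut_*(S)=\Aut^0(S)$ for a class of surfaces $S$ all establish the stronger equality $\Aut_\sharp(S)=\Aut^0(S)$. This is so for surfaces of general type with $q\geq2$ \cite{CLZ,Liu} and for properly elliptic surfaces with $\chi(\sO_S)=0$ \cite{CFGLS}. In the last paper, Catanese, Frapporti, Glei\ss ner, Liu and Sch\"utt ask for examples with $\Aut_*(X)\neq\Aut_\sharp(X)$.

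On a simply connected surface, homotopy theory sees nothing beyond the action on cohomology. Indeed, by Perron and Quinn \cite{Per,Q,GGHKP}, a cohomologically trivial automorphism is isotopic to the identity through homeomorphisms. Whether it lies in $\Aut_*$ is a question about the smooth structure.

Our main result answers the question of \cite{CFGLS} in the lowest possible dimension. Let $J\to\PP^1$ be the elliptic K3 surface
\begin{equation}\label{J}
y^2=x\,(x^2+a(t)x+1),\qquad \deg a=4,\quad a^2-4\ \text{ without multiple roots}.
\end{equation}
Let $S_m$ be the relatively minimal model of a torsor under $J$ whose only multiple fibre lies over $t=\infty$ and has multiplicity $m$. The $2$-torsion section $(0,0)$ acts on $S_m$ by a translation $\s$.

\begin{thm}\label{main}
Let $m\geq 2$ be even.
\begin{enumerate}
\item[(I)] $S_m$ is a simply connected projective properly elliptic surface with $p_g=1$. The involution $\s$ is topologically isotopic to the identity, and
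\[\Aut_\sharp(S_m)=\Aut_\QQ(S_m)=\langle\s\rangle\cong\ZZ/2.\]
\item[(II)] If $m\equiv2\pmod4$ and $m\geq6$, then $\s$ is not $C^\infty$-isotopic to the identity. Hence $\Aut_*(S_m)$ is trivial.
\end{enumerate}
\end{thm}

Part (I) is an instance of the mechanism, found by Catanese, Liu and Sch\"utt \cite{CLS}, by which multiple fibres make torsion translations numerically trivial. The new statement is (II). It says that $\s$ is an \emph{exotic diffeomorphism}. The first of these in dimension four are due to Ruberman \cite{Ru}. The first on irreducible manifolds are due to Baraglia and Konno \cite{BK2}; they are commutators of diffeomorphisms of certain spin complex surfaces. Periodic examples on homotopy spheres have recently been announced \cite{Per4}. To our knowledge, no biholomorphic map of a compact complex surface was known to be exotic.

We deduce (II) from a theorem on smooth bundles $\sX\to S^2$ whose fibre is an oriented $4$-manifold $X$. Write $e,p_1$ for the Euler and Pontryagin classes of the vertical tangent bundle, $[\ \cdot\ ]$ for evaluation on $\sX$, and $c\cdot h$ for the intersection number on a fibre. For $c,h\in H^2(\sX,\QQ)$ put
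\begin{equation}\label{R}
R(c,h):=[\,h(3c^2+2e+p_1)\,]+\tfrac18\,(c\cdot h)\,[\,11c^3+24ce+13cp_1\,].
\end{equation}

\begin{thm}\label{relation}
Let $X$ be a closed, simply connected, non-spin smooth $4$-manifold with $b^+=3$ and $b^-=19$. Assume that every characteristic element $c\in H^2(X,\ZZ)$ with $c^2\geq0$ is of one of two kinds:
\begin{enumerate}
\item[(a)] $c^2=0$ and $SW(c)=\pm1$, in which case we call $c$ basic;
\item[(b)] for some metric and perturbation, the Seiberg--Witten equations of $c$ have no solution.
\end{enumerate}
Then for every smooth bundle $\sX\to S^2$ with fibre $X$ there are signs such that
\[
\sum_{\{c,-c\}\ \mathrm{basic}}\pm R(c,h)=0\qquad\text{for all }h\in H^2(\sX,\QQ).
\]
The sum has one term for each pair $\{c,-c\}$.
\end{thm}

Here $c$ is extended to $\sX$ in any way. The value $R(c,h)$ does not depend on the extension, because $c^2,e,p_1$ take the values $0,24,-48$ on a fibre.

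The application runs as follows. An isotopy from $\s$ to the identity, traversed twice, is a loop in $\Diff(S_m)$, and so defines a bundle over $S^2$. For this bundle and a suitable $h$ we find that every $R(c,h)$ is congruent to $4$ modulo $8$. But $S_m$ has an odd number $m/2$ of pairs of basic classes.

Theorem \ref{relation} comes from the monopole cobordism of Pidstrigach--Tyurin and Okonek--Teleman \cite{PT,OT}, and can be viewed as a version for families of the sum rules of Mari\~no, Moore and Peradze \cite{MMP}. For a single manifold, the ends of the cobordism with one bubble were studied by Feehan and Leness \cite{FL1}; their treatment of all ends \cite{FL2} assumes a gluing hypothesis. We use neither result. When $b^+=3$ and the base is $S^2$, a finiteness property of the Bauer--Furuta groups lets us perturb away all ends with more than one bubble. The remaining ends are analysed directly in Section \ref{s:bubble}.

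The argument does not decide the other even values of $m$. Nor does it reach the question of \cite{Ca} whether all surfaces of general type are rigidified.

\section{Preliminaries}

\subsection{The surfaces and their involutions}
The surface \eqref{J} has eight fibres of type $\mathrm I_1$, and one of type $\mathrm I_{16}$ over $\infty$. The section $P=(0,0)$ passes through the singular point of the Weierstrass fibre over $\infty$. Being of order two, it meets component number $8$ of the cycle.

By Ogg--Shafarevich theory, a Jacobian elliptic surface with a singular fibre has an algebraic torsor with any finite set of prescribed local invariants \cite[Chapter 5]{CD}. At a fibre $\mathrm I_n$ with $n>0$ the invariant lies in $\QQ/\ZZ$, and its order is the multiplicity. Hence $S=S_m$ exists. We write its multiple fibre as $mf$, where $f$ is a cycle of $16$ rational curves. As there is only one multiple fibre, $S$ is simply connected and the class of $f$ is primitive \cite[Chapter II]{FM1}. Moreover
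\[
K_S=(m-1)f,\qquad p_g=1,\qquad b^+=3,\qquad b^-=19 .
\]
From now on $m$ is even, so that $S$ is not spin. We give the bundles $\sO_S(if)$ their natural linearizations. A translation preserves the holomorphic $2$-form, so $K_S\cong\sO_S((m-1)f)$ equivariantly.

\begin{lem}\label{normal}
The involution $\s$ preserves each component $C$ of $f$, and acts by $-1$ on the sections of the trivial bundle $\sO_S(f)|_C$.
\end{lem}
\begin{proof}
The normalized base change $1/t=s^m$ is an \'etale cyclic cover of a neighbourhood of $f$, with central fibre $\mathrm I_{16m}$ \cite[V.10]{BHPV}. Its deck group rotates this cycle freely, so the deck transformation of order two rotates it by $8m$ steps. Translation by $P$ also rotates it by $8m$ steps. The product of these two maps is a lift of $\s$ which preserves every component and sends $s$ to $-s$. Finally, $s$ is a local equation of $f$.
\end{proof}

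\begin{proof}[Proof of Theorem \ref{main} (I)]
By Lemma \ref{normal}, the fixed locus of $\s$ in $f$ has Euler number $16$. The other fixed points are the nodes of the eight fibres $\mathrm I_1$. By the Lefschetz formula $\s$ has trace $22$ on $H^2(S,\ZZ)\cong\ZZ^{22}$, so it acts trivially. By \cite{Per,Q,GGHKP} it is topologically isotopic to the identity.

Since $p_g>0$, the group $\Aut_\QQ(S)$ embeds in the group of torsion sections of $J$ \cite[Theorem 1.1]{CLS}. If a nonzero torsion section meets component $i$ of $\mathrm I_{16}$, the height formula gives $i(16-i)/16=4$, that is, $i=8$. So this group has order two.
\end{proof}

\subsection{Their Seiberg--Witten classes}\label{ss:SW}
Take a K\"ahler metric, and perturb the Seiberg--Witten equations by a large multiple of the K\"ahler form. For one sign of the multiple, the solutions for the class $2D-K_S$ correspond to the effective divisors of class $D$. For the other sign they correspond to those of class $K_S-D$. In the first case the linearized, gauge-fixed equations are complex linear, with kernel $H^0(\sO_D(D))$. See \cite{Br,FM2}.

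If $D$ and $K_S-D$ are both effective, then $0\leq D\leq(m-1)f$. In that case $(2D-K_S)^2=4D^2$ is negative unless $D=if$. For $0\leq i\leq m-1$ we have
\[
h^0(if)=h^2(if)=1,\qquad h^1(if)=0,
\]
so there is exactly one solution, and it is regular. Thus $S$ satisfies the hypotheses of Theorem \ref{relation}, with basic classes
\begin{equation}\label{basic}
c_i=(2i-m+1)f,\qquad 0\leq i\leq m-1 .
\end{equation}

\subsection{Further notation}
Until the end of Section \ref{s:relation}, $X$ and $\sX\to B=S^2$ are as in Theorem \ref{relation}. We set $W:=2e+p_1=p_1(\Lambda^+)$. We choose metrics of volume one on the fibres, such that the metric over some $b_0\in B$ is flat near some point $x_0$. Locally over $B$ we trivialize $\sX$ and identify the bundles of forms and spinors of nearby metrics. The $L^p$ norm is written $\|\cdot\|_p$.

The spinor bundles $S^\pm$ exist only as bundles twisted by $w_2(X)$. All our $SU(2)$-bundles $E$ are twisted in the same way. Equivalently, they are $U(2)$-bundles with a fixed characteristic determinant, carrying a fixed connection. Then $\ad E$ and $S^\pm\otimes E$ are ordinary bundles, and $S^\pm\otimes E$ has a real structure $j$. Put $k(E):=-p_1(\ad E)/4\in\ZZ$. The Dirac operator on $S^+\otimes E$ has complex index $4-k$.

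We write $H(E,E')$ for the real rank $4$ bundle of quaternion linear maps, normed so that $u^*u=|u|^2$. In particular $H(E,E)=\RR\oplus\ad E$. A characteristic element $c$ corresponds to a twisted line bundle $\ell$ with $c_1(\ell^2)=c$, and $k(\ell\oplus\ell^{-1})=-c^2/4$. Note that $c\neq0$ and $c^2\equiv0\pmod 8$.

\section{$PU(2)$ monopoles and their perturbations}

\subsection{Compactness}
A \emph{configuration} is a triple $\ga=(b,A,\Psi)$, where $b\in B$, $A$ is a connection on a bundle $E$ over the fibre, and $\Psi$ is a section of $S^+\otimes E$. Both $A$ and $\Psi$ are of class $L^8_1$. Let $\sB$ be the set of isomorphism classes of configurations with $k\leq1$. The monopole map is
\[
\sF(\ga):=\big(F_A^+-\rho(\Psi),\ D_A\Psi\big)\in L^8 .
\]
Here $\rho(\Psi)$ is the component of $\Psi\otimes\Psi^*$ in $\Lambda^+\otimes\ad E$, so that $\langle\rho(\Psi)\Psi,\Psi\rangle\geq C^{-1}|\Psi|^4$. The map $\sF$ commutes with $j$ and with the scalar action of $S^1$ on spinors. There are three types of configurations.
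\begin{itemize}
\item \emph{Abelian}: $A$ splits as $\ell\oplus\ell^{-1}$, and $\Psi$ is a section of $S^+\otimes\ell$, possibly zero. Here $k\leq1$ forces $c^2\geq0$, so $k\leq 0$.
\item \emph{Of instanton type}: $A$ is irreducible and $\Psi=0$. On these, $\sF$ has index $8k-10$, the parameter $b$ included.
\item \emph{Free}: all others. The gauge group acts freely on them, and $S^1/\{\pm1\}$ acts freely on their classes. Modulo $S^1$ the index is $6k-3$.
\end{itemize}

We say that $\ga_n$ \emph{converges weakly} to $\ga$ if $\|\sF(\ga_n)\|_8$ is bounded, $b_n\to b$, and, after bundle isomorphisms off a finite set, $(A_n,\Psi_n)\to(A,\Psi)$ weakly in $L^8_{1,\mathrm{loc}}$ there. Connections are included as the case $\Psi=0$. We pass to subsequences without comment.

\begin{lem}\label{compact}
Let $\ga_n\in\sB$. Assume that either $\|\sF(\ga_n)\|_8$ or $\|F^+_{A_n}\|_8+\|D_{A_n}\Psi_n\|_8+\|\Psi_n\|_2$ is bounded. Then $\|\Psi_n\|_\infty$, $\|F^+_{A_n}\|_8$ and $\|F_{A_n}\|_2$ are bounded, and a subsequence converges weakly to some $\ga\in\sB$.

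The exceptional points are the atoms of the limit of the measures $|F_{A_n}|^2$. Their masses are multiples of $8\pi^2$, with sum $8\pi^2(k_n-k)$. If there are no atoms and $\sF(\ga_n)$ converges in $L^8$, the convergence is strong.
\end{lem}
\begin{proof}
Pair the Weitzenb\"ock formula $D_A^*D_A=\nabla^*\nabla+\mathrm{scal}/4+F_A^+$ with $\Psi$. In the first case the sign of $\rho$ gives a bound for $\|\Psi\|_4$. In both cases Moser iteration, with the test sections $|\Psi|^{2i}\Psi$, bounds $\|\Psi\|_\infty$, since the remaining terms lie in $L^8$ and $8>4$. The bounds on $F^+$ and on $\|F\|_2^2=8\pi^2k+2\|F^+\|_2^2$ follow.

The rest is Uhlenbeck's compactness argument \cite[\S4.4]{DK}. On a ball of small energy, the Coulomb gauge and the bound on $F^+$ give interior $L^8_1$ bounds. The limit has finite energy, so it extends over the exceptional points as an $L^2_1$ connection \cite{U}, and then as an $L^8_1$ connection by ellipticity. The bounded spinor extends as well. Since $|F^+|^2$ does not concentrate, the atoms are those of the Chern--Weil form. The last assertion is the elliptic estimate in Coulomb gauge relative to the limit.
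\end{proof}

\subsection{Frames}
We need a way to compare connections on different bundles. Fix a connection $A_0$ on $E_0$. For any $A$ on $E$, let $\e(A)$ be the lowest eigenvalue of $\nabla^*\nabla$ on $H(E_0,E)$. An eigensection $u$ for it with $\|u\|_2=1$ will be called a \emph{frame}. We have $\e(A)=0$ exactly when $A\cong A_0$.

\begin{lem}\label{frames}
The function $\e$ is weakly continuous. Where it is small, the following hold.
\begin{enumerate}
\item $\sup|u|\leq1+C\e$ and $\||u|-1\|_2\leq C\e^{1/2}$.
\item The frames form one orbit of the stabilizer of $A_0$, and depend smoothly on $(b,A)$.
\item If $A_n\to A$ weakly, then frames $u_n$ subconverge to a frame of $A$, in $C^1$ off the exceptional set.
\end{enumerate}
\end{lem}
\begin{proof}
(1) follows from Kato's inequalities $\Delta|u|\leq\e|u|$ and $|d|u||\leq|\nabla u|$. For (2), let $u'$ be a unit eigensection orthogonal to the orbit of $u$. If its eigenvalue were small, then by (1) the section $u^*u'$ of $H(E_0,E_0)$ would have norm near $1$ and small derivative. But it is orthogonal to the parallel sections. So there is a uniform spectral gap, which gives (2).

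Points have zero capacity, so cutting off a frame of $A$ shows that $\limsup\e(A_n)\leq\e(A)$. The $u_n$ are uniformly bounded, and locally bounded in $L^8_2$ off the exceptional set. Their limit therefore has norm one and energy at most $\liminf\e(A_n)$. This proves the continuity and (3).
\end{proof}

\subsection{Admissible perturbations}
A function on $\sB$, or a perturbation $\fp$ of $\sF$, is \emph{admissible} if it is $S^1$-equivariant, smooth on the configurations of each bundle, bounded (in $L^8$), and weakly continuous. For $\fp$ the last condition means convergence in $L^8$ on compact sets avoiding the exceptional points. The derivative of $\fp$ is then compact, so $\sF-\fp$ has the same indices and determinant line as $\sF$. Its zero set is weakly compact by Lemma \ref{compact}.

Here is a supply of such objects. Fix $\ga_0=(b',A_0,\Psi_0)$, and a vector $(\varphi,\psi)$ in the target of $\sF$ at $\ga_0$ which is fixed by the isotropy group of $\ga_0$ in the product of the gauge group and $S^1$. For a frame $u$ and $s\in S^1$ put
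\[
d:=\dist(b,b')^2+\e(A)+\|\Psi-su\Psi_0\|_{16}^{16}.
\]
With a bump function $\vartheta$ at $0$ and a small $\delta>0$, define
\begin{equation}\label{bumps}
\beta(\ga):=\int\vartheta(d/\delta)\,du\,ds,\qquad
\fp(\ga):=\int\vartheta(d/\delta)\,(u\varphi u^*,\,su\psi)\,du\,ds .
\end{equation}
These are admissible by Lemma \ref{frames}. As $\delta\to0$, the vector $\fp(\ga_0)/\beta(\ga_0)$ tends to $(\varphi,\psi)$. Also $\|\fp\|_8\leq2\beta\,\|(\varphi,\psi)\|_8$ everywhere.

Countably many of the functions $\beta$ separate points. So weak convergence makes each set
\[\sK_C:=\{\ga\in\sB:\|\sF(\ga)\|_8\leq C\}\]
a compact metrizable space, in which the sets $\{\beta>0\}$ form a basis of the topology.

\section{Connections with one bubble near an abelian connection}\label{s:bubble}

This section proves a gluing theorem in the spirit of Taubes \cite{Ta}. We read off the centre, scale and gluing angle of the bubble from the zero of the frame.

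\subsection{The extended equation}
Fix a characteristic $c$ with $c^2=0$. Extend $\ell$ to $\sX$, and choose smooth connections $A_0$ on $E_0=\ell\oplus\ell^{-1}$ along the fibres. Frames will refer to $A_0$, and we write $F_0^+=F^+_{A_0}$.

We have $\ad E_0=\RR\oplus\ell^2$. On coclosed $\ell^2$-valued $1$-forms, $d^+$ has complex index $-4$. Since $\dim B=2$, there is a family $\tau'$ of complex linear smoothing operators of finite rank such that $d^+-\tau'$ is injective on these forms for every $b$. We extend $\tau'$ by zero to the other summands of $H(E_0,E_0)$. Choose a rank $4$ bundle $O\to B$ of smooth forms complementary to the image. Put $V:=H^+\oplus O$, where $H^+$ is the bundle of self-dual harmonic forms. Then
\begin{equation}\label{iso}
\ker d^*\oplus V\longrightarrow\Omega^+(\ad E_0),\qquad(a,v)\mapsto d^+a-\tau'a-v,
\end{equation}
is an isomorphism.

We consider the equation
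\begin{equation}\label{ext}
F_A^+=u\,\ff\,u^*,\qquad \ff:=F_0^++\tau'(u^*\nabla u)+v+y,
\end{equation}
for a connection $A$ with $\e(A)\leq\e_0$, a frame $u$, and $v\in V$ with $|v|\leq1$. The auxiliary source $y$ satisfies $\|y\|_8\leq1$, and it is zero outside this section.

At $(A_0,1,0)$, a coclosed variation of $A$ does not move the frame to first order, so the linearization of \eqref{ext} is \eqref{iso}. By Lemma \ref{compact} and the inverse function theorem we can choose $\e_0$ so small that
\begin{equation}\label{levelzero}
\text{the only solution with $k\leq0$ and $y=0$ is $A\cong A_0$, $v=0$.}
\end{equation}

\subsection{The shape of the frame}
Write $\sD=d^*+d^+$, and let $r$ be the distance from a point of $X$.

\begin{lem}\label{neck}
Fix a bound for $\|F^+\|_8$. There are $\delta,C>0$ with the following property. Let $r_0<r_1<\delta$, with $r_1/r_0$ a power of $2$, and assume $\int_{r_0/4<r<8r_1}|F|^2<\delta$. Then for $\nu\in\{0,2\}$ and every bundle-valued $1$-form $a$,
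\[
\int_{r_0<r<r_1}r^{-\nu}|a|^2\leq C\big(M(r_0/2)+M(r_1)\big)+C\int_{r_0/2<r<2r_1}r^{2-\nu}|\sD a|^2,
\]
where $M(s):=\int_{s<r<2s}r^{-\nu}|a|^2$.
\end{lem}
\begin{proof}
It suffices to sum, over dyadic $s$, the three-annulus inequality
\[
M(s)\leq\tfrac13\big(M(s/2)+M(2s)\big)+C\int_{s/2<r<4s}r^{2-\nu}|\sD a|^2 .
\]
If this failed for all $\delta$ and $C$, rescaling would produce a solution of the flat equation $\sD a=0$ on $\frac12<r<4$ with $M(1)=1$ and $M(\frac12)+M(2)\leq3$. Such a solution is an orthogonal sum of homogeneous ones, of degrees $n\geq0$ or $n\leq-3$. For each of them $M(s)$ is proportional to $s^{2n+4-\nu}$, and $|2n+4-\nu|\geq2$. Hence $M(\frac12)+M(2)\geq\frac{17}4M(1)$, a contradiction.
\end{proof}

Let $\la(A)$ be the least radius of a ball containing energy $4\pi^2$.

\begin{lem}\label{shape}
Assume that $k(A_n)=1$, that $\|F^+_{A_n}\|_8$ is bounded, and that $\e(A_n)\to0$. Then $\la_n=\la(A_n)\to0$. Rescale by $\la_n$ about the centre of a ball realizing it, and let $r$ be the distance from this centre.
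\begin{enumerate}
\item The $A_n$ converge to the standard instanton on $\RR^4=\mathbb H$. The frames converge in $C^1_{\mathrm{loc}}$ to $xg/\sqrt{1+|x|^2}$, for a unit quaternion $g$.
\item $|u_n(x_n)|\to1$ whenever $r(x_n)/\la_n\to\infty$.
\end{enumerate}
\end{lem}
\begin{proof}
The weak limit is $A_0$, so there is one atom, of mass $8\pi^2$. After rescaling there are no atoms. The limit is a nonflat instanton of energy at most $8\pi^2$, hence the standard one. It takes up the whole atom. So the energy in the neck $R\la_n<r<1/R$ tends to zero when first $n$ and then $R$ tend to infinity.

The rescaled frames converge to a bounded harmonic section. In the singular gauge the instanton is $O(|x|^{-3})$, so such a section has a limit $g$ at infinity, which determines it by the maximum principle. In this gauge $(1+|x|^{-2})^{-1/2}g$ is harmonic. This gives the formula in (1) for some $g\in\mathbb H$, and $|g|=1$ will follow from (2).

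The form $\sD\nabla u=(\e u,\ F_A^+u-uF_0^+)$ is bounded in $L^8$. By Lemma \ref{neck} with $\nu=2$, the integral of $r^{-2}|\nabla u_n|^2$ over the neck tends to zero in the same double limit. Since $\Delta|u|^2=2\e|u|^2-2|\nabla u|^2$, Green's formula gives
\[
\big|1-|u_n(x_n)|^2\big|\leq C\e(A_n)+C\int\dist(x_n,\cdot)^{-2}|\nabla u_n|^2 .
\]
The region $r<R\la_n$ contributes $O(\la_n^2/r(x_n)^2)$, and on $r>1/R$ we have $\nabla u_n\to0$ uniformly. The ball of radius $r(x_n)/2$ about $x_n$ contributes $o(1)$, because on the rescaled ball $\nabla u_n$ tends to zero in $L^2$ and is bounded in $C^{1/2}$. On the rest of the neck $\dist(x_n,\cdot)\geq r/3$. This proves (2).
\end{proof}

Shrink $\e_0$. By Lemma \ref{shape}, the frame of every solution of \eqref{ext} with $k=1$ has exactly one zero $z$, and this zero is transverse. Consider
\[
\om:=(\nabla u^*\wedge\nabla u)^+(z)\in\Lambda_z^+\otimes\ad E_0 .
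\]
For the standard instanton this is $\bar g\,(d\bar x\wedge dx)\,g$. The positive multiples of these tensors form a bundle of cones $\sC\to\sX$, with fibre $\RR_{>0}\times SO(3)$. The tensor $\om$ makes a small angle with $\sC$, so it has a nearest point $\hat\om\in\sC_z$. Moreover $|\hat\om|$ is comparable to $\la(A)^{-2}$. We obtain a continuous map
\[\Theta(b,A,u,v):=(z,\hat\om)\in\sC,\]
which commutes with rotation of the frame. If $|\hat\om_n|\to\infty$ and $y_n\to0$, the weak limit has $k\leq0$. By \eqref{levelzero}, $\e(A_n)$ and $v_n$ then tend to zero.

\subsection{Uniqueness and regularity}

\begin{lem}\label{unique}
There is $\Lambda$ such that, for $\|y\|_8<1/\Lambda$, a solution of \eqref{ext} with $k=1$ and $|\hat\om|>\Lambda$ is determined up to isomorphism by $\Theta$. At such a solution the linearized equation, with $b$ and $y$ fixed, is surjective.
\end{lem}
\begin{proof}
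Suppose that $(A,u,v)$ and $(A',u',v')$ run through a sequence of pairs of non-isomorphic solutions with the same $y$ and $\Theta$, where $y\to0$ and $|\hat\om|\to\infty$. Let $w$ be the section of $H(E,E')$ which minimizes $\|\nabla w\|_2^2+\|u'-wu\|_2^2$. Put
\[
a=\nabla w,\quad \xi=u'-wu,\quad\varrho=|w|^2-1,\quad\eta^2=\|a\|_2^2+\|\xi\|_2^2+|v'-v|^2 .
\]
Then $\eta>0$, and the test section $u'u^*$ shows that $\eta\to0$.

\emph{Step 1: estimates.} The Euler--Lagrange equation, the eigenvalue equations and \eqref{ext} give
\begin{align}
d^*a&=\xi u^*,\qquad d\varrho=2\langle a,w\rangle,\label{e1}\\
\nabla^*\nabla\xi&=(\e'-\e)u'+(\e+|u|^2)\xi-2\nabla^*(au),\label{e2}\\
d^+a&=u'(\ff'-\ff)u'^*w+u'\ff\,(\varrho u^*+\xi^*w)+\xi\ff u^*,\label{e3}\\
u'^*\nabla u'-u^*\nabla u&=(\varrho u^*+\xi^*w)\nabla u+u'^*(au+\nabla\xi).\label{e4}
\end{align}
By \eqref{e1}, $\Delta|w|\leq|u||u'|$, so $w$ is uniformly bounded. Pairing \eqref{e2} with $u'$ gives $|\e'-\e|\leq C\eta$. Pairing it with $\xi$ then gives $\|\nabla\xi\|_2\leq C\eta$, hence $\|\xi\|_4\leq C\eta$. We have $\|d\varrho\|_2\leq C\eta$ and $\int\varrho|u|^2=\|u'-\xi\|_2^2-1=O(\eta)$, so $\|\varrho\|_4\leq C\eta$. By \eqref{e4}, $\|\ff'-\ff\|_\infty\leq C\eta$. Therefore $\|\sD a\|_2\leq C\eta$.

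\emph{Step 2: the limit on $X$.} Divide $a,\xi,\varrho,v'-v,\e'-\e$ by $\eta$, and denote the weak limits by dots. Off the bubble point, $u$, $u'$ and $w$ tend to $1$. The limits lie in $L^2$ and a point has zero capacity, so the limiting equations hold on all of $X$. Put $\alpha=\dot a+\nabla\dot\xi$.

By \eqref{e1} and \eqref{e2}, $d^*\alpha$ is the constant $\dot\e$, which must therefore vanish. The function $\dot\varrho+2\re\dot\xi=\lim(|u'|^2-|u|^2)/\eta$ has mean zero, and its differential is $2\re\alpha$. So it is harmonic, hence zero, and $\alpha$ takes values in $\ad E_0$. Now \eqref{e3} and \eqref{e4} give
\[
d^+\alpha=\tau'\alpha+\dot v+F_0^+(\dot\varrho+2\re\dot\xi)=\tau'\alpha+\dot v .
\]
By \eqref{iso}, $\alpha=0$ and $\dot v=0$. Then \eqref{e1} reads $\nabla^*\nabla\dot\xi+\dot\xi=0$, so $\dot\xi=0$ and $\dot a=0$.

Consequently $\|a\|_2/\eta\to1$, while $a/\eta\to0$ in $L^2$ away from the bubble point. By Lemma \ref{neck} with $\nu=0$, there is $R$ with
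\begin{equation}\label{mass}
\liminf\ \eta^{-2}\int_{r<R\la}|a|^2>0 .
\end{equation}

\emph{Step 3: the limit on the bubble.} Rescale by $\la$ about $z$. As the two values of $\Theta$ agree, $(A,u)$ and $(A',u')$ have the same limit, which we again call $(A,u)$. The sections $w$ converge in $C^1_{\mathrm{loc}}$ to a bounded harmonic section $w_\infty$. By \eqref{mass}, $\eta=O(\la)$. The bound on $\|\xi\|_4$ then shows that $(1-w_\infty)u\in L^4(\RR^4)$. A harmonic section in $L^4$ vanishes, so $w_\infty=1$.

Multiply the rescaled $\nabla w,\xi,\varrho$ by $\la/\eta$. The results are bounded in $L^2$, $L^4$, $L^4$ respectively. Elliptic bootstrapping in \eqref{e1}--\eqref{e3} makes them converge, locally in $C^0$, $C^1$, $C^0$, to limits $\hat a,\hat\xi,\hat\varrho$. These satisfy
\[
\sD\hat a=0,\qquad\nabla^*\nabla\hat\xi=-2\nabla^*(\hat au),\qquad d\hat\varrho=2\re\hat a,
\]
and $\hat a\neq0$ by \eqref{mass}. The real part of $\hat a$ is an $L^2$ harmonic form on $\RR^4$. So it vanishes, and so does $\hat\varrho$.

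On $\RR^4$ the operator $\sD$ consists of two copies of the Dirac operator coupled to $\ad E$, so its $L^2$ kernel has dimension $8$. Hence $\hat a=\iota_YF_A$, where the vector field $Y$ is the sum of a translation, a dilation and a self-dual rotation. The flow of $Y$ preserves instantons and harmonic sections, so $\nabla_Yu\in L^4$ solves the equation for $\hat\xi$. By uniqueness in $L^4$, $\hat\xi=\nabla_Yu$.

Both frames vanish at $z$. Thus $\hat\xi(0)=0$, that is, $Y(0)=0$. The normalized difference $\om'-\om$ therefore tends to the derivative of $\om$ along the linear field $Y$. This derivative is tangent to the cone, and it is nonzero because $Y\neq0$. But $\om$ and $\om'$ have the same nearest point, so their difference is normal to the cone. This contradiction proves uniqueness.

\emph{Step 4: surjectivity.} Let $(\dot A,\dot u,\dot v)$ solve the linearized equation. Impose the eight conditions that $\dot u(z)=0$ and that $\dot\om$ be normal to the cone. Put $a=\dot A+\nabla\dot w$, $\xi=\dot u-\dot wu$ and $\varrho=2\re\dot w$, where $\dot w$ minimizes $\|a\|_2^2+\|\xi\|_2^2$. Then \eqref{e1}--\eqref{e4} hold with $w=1$, with $u'=u$, and with variations in place of differences. Steps 1--3 show that $\eta=0$ for large $\Lambda$, so our vector is tangent to the gauge orbit. Thus the kernel modulo gauge has dimension at most $8$. The index is $-4+\dim V+1=8$, where the last term counts the choice of frame.
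\end{proof}

\subsection{The end of the extended moduli space}
Let $\tilde\sY$ be the space of solutions of \eqref{ext} with $y=0$, $k=1$ and $|\hat\om|>\Lambda$, with $b$ ranging over $B$.

\begin{prop}\label{gluing}
For large $\Lambda$, the space $\tilde\sY$ is a transversely cut out $10$-manifold, and $\Theta$ maps it homeomorphically onto $\{|\hat\om|>\Lambda\}\subset\sC$.
\end{prop}
\begin{proof}
For large $\Lambda$ the inequalities $\e\leq\e_0$ and $|v|\leq1$ are strict. By Lemma \ref{unique}, $\tilde\sY$ is a $10$-manifold and $\Theta$ is injective. A bound on $|\hat\om|$ excludes atoms, so $\Theta$ is proper. The target is a connected $10$-manifold. By invariance of domain, it remains to show that $\tilde\sY$ is not empty.

Over $b_0$, splice an instanton of scale $\la$ centred at $x_0$ into $A_0$, cutting off both connections in the annulus $\sqrt\la<r<2\sqrt\la$. The result $A_\la$ has $F^+$ uniformly bounded, and zero for $r<\sqrt\la$. It converges weakly to $A_0$. By Lemma \ref{shape},
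\[
y_\la:=u^{-1}F^+_{A_\la}(u^*)^{-1}-F_0^+-\tau'(u^*\nabla u)
\]
is well defined and tends to zero in $L^8$. Fix a small $\la$, and consider the solutions over $b_0$ with $|\hat\om|>\Lambda$ and source $sy_\la$, where $-2<s<2$. They form a $9$-manifold, on which $(\Theta,s)$ is injective and proper as before. It contains $(A_\la,u,0)$ at $s=1$. So $(\Theta,s)$ is surjective, and there are solutions with $s=0$.
\end{proof}

\section{Smooth bundles over the sphere}\label{s:relation}

We now prove Theorem \ref{relation}. Pulling back by a map $B\to B$ of degree $n$ multiplies every $R(c,h)$ by $n$, so we may do this freely for $n\neq0$.

\subsection{A model equation for each basic class}
The Dirac index bundle of a basic class $c$ has rank $2$ and degree
\begin{equation}\label{I}
I(c)=\tfrac1{48}[c^3-cp_1].
\end{equation}
After a pull-back of degree two and a twist of $\ell$ by a line bundle from $B$, we may assume that $I(c)=0$. Choose one class $c$ in each basic pair, and use the notation of Section \ref{s:bubble} for it.

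Choose finite rank smoothing operators $\tau$ such that $D_{A_0}+\tau$ is surjective on $S^+\otimes\ell$ for all $b$. Its kernel is then a trivial bundle $\CC^2$. Extend $\tau$ to $S^+\otimes\ell^{-1}$ so that it commutes with $j$. Given $(A,\Psi)$ and a frame $u$, let $(\zeta,\zeta')\in\CC^2\oplus\CC^2$ be the orthogonal projections of $u^*\Psi$ to the two kernels, and write $\zeta=(\zeta_1,\zeta_2)$.

The bundle $H^+$ is trivialized by projection onto a fixed maximal positive subspace of $H^2(X,\RR)$. Let $q\colon\CC^2\to H^+\cong\RR^3$ be the quadratic Hopf map, with a sign to be chosen below. Let $\iota\colon\CC^2\to O$ be a bundle injection. Where $\e(A)$ is small, define
\[
\sG_c(\ga):=\Big(F_A^+-u\big(F_0^++\tau'(u^*\nabla u)+v\big)u^*,\ \ D_A\Psi+u\tau u^*\Psi\Big),
\]
with
\begin{equation}\label{v}
v=\big(q(\zeta)-q(1,0),\ \zeta_1\,\iota(\overline{\zeta'})\big)\in H^+\oplus O .
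\end{equation}
This is independent of the frame and $S^1$-equivariant. It vanishes on the sphere $\Sigma_c\cong B$ of abelian configurations $(b,A_0,\Phi_0)$, where $\Phi_0$ is the kernel element $(1,0)$. For the opposite class we put $\sG_{-c}=j\sG_cj$ and $\Sigma_{-c}=j\Sigma_c$.

On abelian configurations $(A_0+a,\Phi)$ with $d^*a=0$, the map $\sG_c$ agrees to first order along $\Sigma_c$ with
\begin{equation}\label{phi0}
\phi^0_c(a,\Phi):=\big(d^+a-q(\zeta)+q(1,0),\ D_{A_0+a}\Phi+\tau\Phi\big),
\end{equation}
where $\zeta$ is computed with $u=1$. In each fibre $\phi_c^0$ has exactly one orbit of zeros, and it is regular.

\begin{lem}\label{model}
For solutions of \eqref{ext} with $\e(A)$ small, the operator
\[P_A\Psi:=(D_A\Psi+u\tau u^*\Psi,\ \zeta,\ \zeta')\]
satisfies $\|\Psi\|_2\leq C\|P_A\Psi\|_{L^8\oplus\CC^4}$. Zeros of $\sG_c$ with $|v|\leq1$ and $\e\to0$ converge weakly to $\Sigma_c$. Those with $k\leq0$ lie on $\Sigma_c$.
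\end{lem}
\begin{proof}
A sequence of unit spinors violating the estimate is uniformly bounded by Lemma \ref{compact}. It therefore converges in $L^2$ to a unit vector in $\ker P_{A_0}=0$, which is absurd. So zeros with $\e\to0$ have bounded spinors, and converge weakly to zeros with $A=A_0$. By \eqref{levelzero}, a zero with $k\leq0$ has $A=A_0$ and $v=0$. Then \eqref{v} gives $\zeta\in S^1\cdot(1,0)$ and $\zeta'=0$.
\end{proof}

\subsection{Removing all other singular solutions}

\begin{prop}\label{perturb}
After a pull-back of nonzero degree, there is an admissible perturbation $\fp$ such that
\begin{enumerate}
\item $\sF-\fp=\sG_c$ in a weak neighbourhood of $\Sigma_c$, for each basic $c$;
\item every zero of $\sF-\fp$ outside the spheres $\Sigma_c$ is free and has $k=1$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: the abelian equations.} Let $c$ be characteristic with $c^2\geq0$. Its abelian configurations in Coulomb gauge form a Banach bundle $\sH_c\to B$. On it $\sF$ is the Seiberg--Witten map $\phi_c$, an $S^1$-equivariant compact perturbation of $(d^+,D_{A_0})$. By Lemma \ref{compact}, each $\sK_C$ meets only finitely many $\sH_c$, in bounded sets. In particular only finitely many $\phi_c$ have zeros, and pulling back the metrics does not enlarge this finite set.

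Take one $c$ from each pair in this set. If $c$ is basic, let $\phi_c^0$ be \eqref{phi0}. Otherwise put $\phi^0_c=(d^+a+\eta_0,D_{A_0}\Phi)$, with a nowhere zero section $\eta_0$ of $H^+$; this map has no zeros.

Consider the nowhere zero equivariant compact perturbations of $(d^+,D_{A_0})$ on a large sphere bundle in $\sH_c$. By finite dimensional approximation \cite[\S2]{BF}, their homotopy classes are the fibrewise stable $S^1$-homotopy classes of maps $S^{\ind D}\to S^{H^+}$. Note that no condition is imposed where $\Phi=0$, so no chamber is fixed. Over one point of $B$, the classes of $\phi_c$ and $\phi_c^0$ agree. In case (b) both are zero. In case (a) the group is $\pi^2(\CC\PP^1)=\ZZ$ and both are generators, so they agree for the right sign of $q$.

The difference of the two classes over $B$ therefore comes from
\[
\{S^2\wedge S^{\CC^n},S^3\}^{S^1}=\{S^{\CC^n},S^1\}^{S^1},\qquad n=2+c^2/8 ,
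\]
where $S^1$ acts trivially on the targets. The cofibre sequence $S(\CC^n)_+\to S^0\to S^{\CC^n}$ shows that this group is a quotient of the reduced stable cohomotopy group $\tilde\pi^0(\CC\PP^{n-1})$, which is finite. A pull-back multiplies the element by the degree. So we may assume that the two classes agree over $B$, for each of our finitely many $c$.

We insert a homotopy in a spherical shell. This gives a map $\phi_c-\fp_0$ which equals $\phi_c$ outside the shell, equals $\phi_c^0$ inside it, and has no zeros on it. Here $\fp_0$ is continuous and equivariant, with relatively compact image. We transport $\fp_0$ to $\sH_{-c}$ by $j$; the two definitions agree on the common locus $\Phi=0$. For all other classes put $\fp_0=0$.

\emph{Step 2: passage to an admissible perturbation.} Near $\Sigma_c$ put $\fm=\sF-\sG_c$. Using \eqref{bumps}, choose a $j$-invariant admissible function $0\leq\chi\leq1$ which has small support and equals $1$ near all the $\Sigma_c$. Then $\chi\fm$ is admissible; the term $\rho(\Psi)$ is bounded because $\|\Psi\|_{16}$ is bounded on the support. Put $\sF'=\sF-\chi\fm$.

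If the support is small enough, the only abelian zeros of $\sF'-(1-\chi)\fp_0$ are the $\Sigma_c$. Otherwise, as the support shrinks, further zeros would converge to some $\Sigma_c$, and strongly so by Lemma \ref{compact}. But there our map is a convex combination of $\sG_c$ and $\phi_c^0$, which have the same nondegenerate derivative. We now fix $\chi$ and replace $\fp_0$ twice.

First we make it weakly continuous. Realize the target of $\phi_c$ as an equivariant direct summand of a trivial Banach bundle. Let $Q$ be the closed convex hull of $0$ and the values of $\fp_0$, and let $Q_b$ be its projection to the fibre over $b$. The set $T\subset\sH_c$ on which $\sF'\in Q_b$ is compact, so its topology is also induced by the $C^0$ norm. By Dugundji's theorem \cite{Du}, $\fp_0|_T$ extends to a $C^0$-continuous map $\sH_c\to Q$. Project this map to the target and average over $S^1$, to obtain $\fp_1$. Every abelian zero of $\sF'-(1-\chi)\fp_1$ lies in $T$, so the zero set is unchanged. We use $j$ for the class $-c$, as before.

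Next choose $C>\sup\|\chi\fm\|_8+2\sup\|\fp_1\|_8$. The abelian part of $\sK_C$ is weakly compact, and its topology is the $C^0$ topology. Off the interior of $\{\chi=1\}$, the norm of $\sF'-(1-\chi)\fp_1$ has a lower bound $\delta>0$ on it. Cover it by finitely many sets $\{\beta_i>0\}$, where $(\beta_i,\fp^i)$ are as in \eqref{bumps} and $\fp^i/\beta_i$ is within $\delta/2$ of $\fp_1$ at the abelian points of $\sK_C$ in that set. Let $\fp_2=\sum\fp^i/\sum\beta_i$, cut off where $\sum\beta_i$ is smaller than its minimum on the abelian part of $\sK_C$. Then $\fp_2$ is admissible, and $\|\fp_2\|_8\leq2\sup\|\fp_1\|_8$. So all zeros of $\sF'-(1-\chi)\fp_2$ lie in $\sK_C$, and the abelian ones are exactly the $\Sigma_c$.

\emph{Step 3: negative index.} It remains to remove the zeros of instanton type, and the free zeros with $k\leq0$. All of them have negative index, and by Lemma \ref{model} none lies near a sphere $\Sigma_c$. Order these finitely many strata by increasing $k$, with instanton type first for equal $k$. By Lemma \ref{compact}, the first nonempty stratum is compact. Finitely many perturbations \eqref{bumps}, supported away from the $\Sigma_c$, span the cokernels along it. By the Sard--Smale theorem a small generic combination of them empties it. By compactness, this creates no abelian zeros and no zeros in the earlier strata. We conclude by induction.
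\end{proof}

\subsection{Proof of Theorem \ref{relation}}
We use the localized Euler class of an oriented Fredholm section with compact zero set \cite{Br}. It is unchanged by finite dimensional reduction, and the class of a boundary is zero.

Regard $\sF-\fp$ as a section, of index $3$, over the free configurations with $k=1$ modulo $S^1$. Its determinant line is that of the anti-self-duality operator, which is orientable \cite[\S7.1]{DK}. Fix a small regular value $\e_1$ of the functions $\e$ on the spaces $\tilde\sY$. Near each $\Sigma_c$ remove the configurations with $\e<\e_1$. By Lemma \ref{model} and Proposition \ref{perturb}, the remaining zero set is compact, and its boundary lies in the hypersurfaces $\e=\e_1$. Let $\mathbf L_c$ be the Euler class, of dimension $2$, of $\sG_c$ on this hypersurface. With $\EE$ the universal bundle, put
\[
\mu:=\int_Xp_1(\ad\EE)\,h .
\]
Then
\begin{equation}\label{stokes}
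\sum_{c\ \mathrm{basic}}\langle\mu,\mathbf L_c\rangle=0 .
\end{equation}

The conjugation $j$ exchanges the boundary pieces of $c$ and $-c$, and preserves $\mu$ and $\e$. It acts on the determinant line by $(-1)^{\ind D_A}=-1$, and it also reverses the circle. So it preserves the orientation of the quotient, and $c$ and $-c$ contribute equally to \eqref{stokes}. It remains to show that
\begin{equation}\label{goal}
\langle\mu,\mathbf L_c\rangle=\pm4R(c,h).
\end{equation}

\emph{Step 1: the base.} Let $\sY$ be the quotient of $\{\e=\e_1\}\subset\tilde\sY$ by rotation of the frame. This rotation defines a twisted line bundle $N$, such that the frames are sections of $H(\EE_0,\EE)$ over $\sY\times_B\sX$, with $\EE_0=\ell N\oplus(\ell N)^{-1}$. Put $t=c_1(N^2)$.

The quotient of $\sC$ by the rotation is $\RR_{>0}\times Z$, where $z\colon Z\to\sX$ is the sphere bundle of $\Lambda^+$. By Proposition \ref{gluing}, the hypersurface $\sY$ separates the two ends of $(\Lambda,\infty)\times Z$, so it is homologous to $\pm Z$. The tensor $\hat\om$ identifies $\RR\oplus z^*\ell^2N^2$ with $z^*\Lambda^+$. Hence $\theta=t+z^*c$ is the Euler class of the vertical tangent bundle of $Z$, and $\theta^2=z^*W$, $z_*\theta=2$. It follows that
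\begin{equation}\label{push}
\tfrac12z_*t^2=-2c,\qquad\tfrac12z_*t^3=3c^2+W,\qquad\tfrac12z_*t^4=-4(c^3+cW).
\end{equation}

The universal frame vanishes transversely along the graph $\Gamma$ of $z$. The Euler class of $H(\EE_0,\EE)$ is $\frac14(p_1(\ad\EE_0)-p_1(\ad\EE))$, so $p_1(\ad\EE)=(c+t)^2-4\Gamma$. With $\varpi$ the generator of $H^2(B)$, we get
\begin{equation}\label{mu}
\mu=2(c\cdot h)\,t+[c^2h]\,\varpi-4z^*h .
\end{equation}

\emph{Step 2: the obstruction bundle.} Use the scalar circle to make $\zeta_1>0$. Then $\Psi$ is a section of $S^+\otimes\EE\otimes N^{-1}$, and $\zeta'\in\CC^2\otimes N^{-2}$. Treat $v$ as an independent unknown. The curvature equation cuts out $\sY$ transversely. The first component of \eqref{v} determines $\zeta$, close to $(1,0)$, as a function on $\sY$. After conjugating the second component, we are left with a complex affine system for $\Psi$. Its linear part is $P_A$ followed by $\zeta'\mapsto\zeta_1\bar\iota\zeta'$.

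By Lemma \ref{model} this linear part is injective, and all solutions of the system lie near $\Sigma_c$. So $\mathbf L_c=\pm c_3(\Xi)\cap[\sY]$, where the cokernel $\Xi$ is an extension of
\[
\overline{O/\iota\CC^2}\otimes N^{-2}\qquad\text{by}\qquad(\operatorname{coker}P_A)\otimes N^{-1}.
\]
The operator $P_A$ has index $3-4=-1$ and commutes with $j$. Its cokernel is therefore a line bundle with a real structure, whose rational Chern class vanishes. Thus
\[
c_3(\Xi)=-\tfrac12\,t\,(t^2+o\,\varpi t),\qquad o:=\deg O .
\]
The bundle $O$ is the index of the Dirac operator coupled to $S^+\otimes\ell^2$. Since $[cp_1]=[c^3]$, the families index theorem gives
\[
o=\big[\exp(c)\,(2+\tfrac14W-\tfrac1{12}p_1)\big]=\tfrac12[c^3+ce].
\]

\emph{Step 3: the integral.} The class $3c^2+W$ vanishes on a fibre. By \eqref{push} and \eqref{mu},
\begin{align*}
\langle\mu\,c_3(\Xi),Z\rangle&=4[h(3c^2+W)]+8(c\cdot h)\big([c^3+cW]-o\big)\\
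&=4[h(3c^2+W)]+12(c\cdot h)[c^3+ce].
\end{align*}
As $[cp_1]=[c^3]$, this equals $4R(c,h)$. This proves \eqref{goal} and Theorem \ref{relation}.\qed

\section{Properly elliptic surfaces with an exotic involution}

Let $S=S_m$ with $m\geq6$ even, and suppose that $\s$ is $C^\infty$-isotopic to the identity.

\subsection{The bundle defined by an isotopy}
The mapping torus of $\s$ is then the boundary of a trivial bundle $S\times D$ over a disc. Pull this bundle back by the squaring map of $D$, and glue in a second copy of $S\times D$. We obtain a bundle $\sX\to S^2$, with an involution covering a rotation of $S^2$. It acts as the identity on the fibre over one pole, and as $\s$ on the fibre over the other.

A $\s$-linearized line bundle or spin$^c$ structure on $S$ passes to the mapping torus and extends over $S\times D$. So it gives an equivariant one on $\sX$. We apply this to the following objects.
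\begin{itemize}
\item The bundle $\sO_S(f)$ and the canonical spin$^c$ structure. Twisting the two extensions by $H^2(D,\partial D)$ changes $\det\otimes\,\sO((m-1)f)$ by multiples of $m-1$ and of $2$. These are coprime, so we can make this bundle trivial. Writing $f$ for the extended class as well, we get equivariant spin$^c$ structures $\mathfrak s_i$ on $\sX$ whose classes are given by \eqref{basic}.
\item A smooth line bundle whose class $h$ has $h\cdot f$ odd. It exists because $f$ is primitive. It is linearizable because $\s^*h=h$, $S$ is simply connected, and $\s$ has a fixed point.
\end{itemize}
Let $\kappa_i=\frac14(c_i^2-W)$ be the second Chern class of the positive spinor bundle of $\mathfrak s_i$. Using \eqref{I}, we can rewrite \eqref{R} in terms of integers:
\begin{equation}\label{Rint}
R(c_i,h)=4\,[h(c_i^2-\kappa_i)]+3\,(c_i\cdot h)\big([c_i^3]-2I(c_i)-2[c_i\kappa_i]\big).
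\end{equation}

\subsection{Congruences}

\begin{lem}\label{mod2}
The number $[hf^2]$ is odd, and every $[h\kappa_i]$ is even.
\end{lem}
\begin{proof}
Put $G=\ZZ/2$. Integrating a class in $H^6_G(\sX,\ZZ)$ along the fibres gives the Chern class of a $G$-line bundle on $S^2$. Its degree is odd exactly when the characters at the two poles differ. For our classes the character at the first pole is trivial. At the second it is the equivariant integral over $S$, which lies in $H^2(BG,\ZZ)=\ZZ/2$.

By Lemma \ref{normal}, the equivariant class $f$ restricts on each component of the curve $f$ to the generator of $H^2(BG,\ZZ)$. So the integral of $hf^2$ is $h\cdot f=1\in\ZZ/2$. On $S$ the spinor bundle is $\sO(if)\oplus\sO(if-K_S)$. Hence $\kappa_i$ restricts to $i(i-m+1)f^2$, and this coefficient is even.
\end{proof}

The next lemma is a relative form of the parity theorem of Baraglia and Konno \cite[Corollary 1.3]{BK1}.

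\begin{lem}\label{mod4}
$I(c_i)\equiv0\pmod4$ for all $i$. Consequently $[f^3]\equiv0\pmod8$.
\end{lem}
\begin{proof}
We work over the disc $D$ that bounds the mapping torus. On the boundary we use a $\s$-invariant K\"ahler metric and the perturbation of Section \ref{ss:SW}, and we extend both generically. As $b^+>2$, the parametrized Seiberg--Witten moduli space is a compact oriented surface $\pi\colon M\to D$. The map $\partial M\to\partial D$ is a diffeomorphism, so the Euler number $e(M)$ is odd.

Let $\sL_1$ be the family over $M$ of linearized, gauge-fixed equations along the fibres. Let $\sL_s$ be obtained from it by multiplying the spinor by $s\in[0,1]$. Over $\partial M$ these families are the mapping tori of one path of $\s$-equivariant complex linear operators on $S$. There $\sL_1$ is invertible, while $\sL_0$ has kernel $H^0(if)\oplus H^2(if)$ and cokernel $H^0(\sO_S)\oplus H^2(\sO_S)$. On all four spaces $\s$ acts trivially.

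On each eigenspace of $\s$ the path has index zero, and the non-invertible complex operators have real codimension two. So we can make the whole path invertible by adding equivariant operators of finite rank, which vanish for $s=1$ and map the kernel onto the cokernel for $s=0$. We obtain an index class in $KO(M,\partial M)$ which is independent of $s$.

For $s=1$ this class is $TM-\pi^*TD$, trivialized on the boundary by $d\pi$. Its second Stiefel--Whitney number is $e(M)-1\equiv0$. For $s=0$ it is
\[(\pi^*\ind D)\otimes U-(\RR\oplus H^+),\]
where $U$ is the line bundle of the constant gauge transformations, and all terms carry their constant trivializations on $\partial M$. The trivialization of $H^+$ extends over $D$. The bundle $\ind D$ has rank $2$ and relative degree $I(c_i)/2$. So the same number equals $I(c_i)/2+2\deg U$ modulo $2$, and $I(c_i)/2$ is even.

Finally, both $f$ and $3f$ occur among the $c_i$, and $I(3f)-3I(f)=\frac12[f^3]$.
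\end{proof}

\subsection{Proof of Theorem \ref{main} (II)}
Let $m\equiv2\pmod4$. The sum in Theorem \ref{relation} then has an odd number $m/2$ of terms.

First apply that theorem with $f$ in place of $h$. By \eqref{Rint} it gives
\[\sum\pm[f(c_i^2-\kappa_i)]=0 .\]
The numbers $[f\kappa_i]$ differ from one another by integral multiples of $[f^3]$, which is divisible by $8$ by Lemma \ref{mod4}. As the number of terms is odd, every $[f\kappa_i]$ is divisible by $8$.

Now apply the theorem with $h$. By Lemma \ref{mod4} and what we have just proved, the second summand of \eqref{Rint} is divisible by $8$. By Lemma \ref{mod2}, the first is congruent to $4$ modulo $8$. An odd number of such terms cannot add up to zero, whatever their signs.

Hence $\s$ is not $C^\infty$-isotopic to the identity. By part (I), $\Aut_*(S_m)$ is trivial.\qed

\end{document}
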